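# Mott lobes of lattice bosons: mean-field theory as an exact bound, and its 1/z error

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Repulsion can stop a quantum fluid from flowing. Bosons in an optical lattice give the simplest example: at integer filling and small enough hopping, they form an incompressible Mott insulator. The usual account of this phase is a mean-field theory (Fisher *et al.*, 1989; Sheshadri *et al.*, 1993), reviewed in Section 3 of the lectures of Georges and Giamarchi (2013). For $n$ bosons per site, repulsion $U$, hopping $t$ and connectivity $z$, it predicts the gap

$$\Delta_{\rm MF}=\sqrt{U^2-2(2n+1)UJ+J^2},\qquad J\equiv zt<J_*\equiv\frac{U}{2n+1+2\sqrt{n(n+1)}}. \tag{1}$$

This formula is obtained by discarding fluctuations. What does it tell us about the actual Hamiltonian?

The rigorous answers known to us concern limiting cases. General stability theorems give a gap at sufficiently small $t/U$ (Yarotsky, 2006; Del Vecchio *et al.*, 2023). Fernández *et al.* (2006) located the edge of the first lobe to first order in $t$, with at most two bosons per site. Explicit gaps are known for other models, namely hard-core bosons in a staggered potential (Aizenman *et al.*, 2004) and half-filled fermions (Grover, 2026). At infinite connectivity, Bru and Dorlas (2003) solved the complete graph. Farhat *et al.* (2026a) proved that the ground-state energy per site tends to its mean-field value, and Farhat *et al.* (2026b) established the phase diagram of the mean-field functional itself. Convergence of the energy per site does not, however, give a gap at any finite $z$.

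We prove the following for the untruncated model, uniformly in the system size.

- On every graph, the true Mott lobe contains the whole mean-field lobe. Both the charge gap $\Delta$ and the gap at fixed particle number are at least $\Delta_{\rm MF}$.
- At every temperature, the one-particle correlations decay exponentially wherever the normal mean-field solution is linearly stable.
- When all sites are equivalent, the error in (1) is exactly of order $1/z$. For fixed $0<J<J_*$ one has $c/z\le\Delta-\Delta_{\rm MF}\le C/z$, and for fixed $J>J_*$ one has $\Delta\le C/z$.

The paper is arranged as follows. Section 2 defines the model. Section 3 recalls a positivity property of two copies of the system, due to Miyao (2016), and uses it to order the excitations. Section 4 bounds the Green's function, and Section 5 converts that bound into a gap. Section 6 treats the $1/z$ correction, and Section 7 lists what is left open.

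## 2 The Bose–Hubbard model and its mean-field lobes

### 2.1 Hamiltonian and gaps

On a finite set of $N_s\ge2$ sites, consider

$$H=-\sum_{ij}t_{ij}b_i^\dagger b_j+\frac U2\sum_i\hat n_i(\hat n_i-1)+\sum_i(v_i-\mu)\hat n_i, \tag{2}$$

with $U>0$, $t_{ij}=t_{ji}\ge0$ and $t_{ii}=0$. The bonds with $t_{ij}>0$ form a connected graph, with graph distance $r_{ij}$. We denote by $J$ the largest eigenvalue of the matrix $t$; on a regular lattice it equals $zt$.

Each $N$-particle sector is finite-dimensional, and its energies exceed $UN^2/2N_s-{\rm const}\cdot N$. All thermal traces below therefore converge and can be differentiated with respect to $t_{ij}$.

Let $E_N$ be the lowest $N$-particle energy at $\mu=0$. By the Perron–Frobenius theorem, the corresponding state $\Psi_N$ is unique and has strictly positive components in the occupation basis. For $N\ge1$, the edges of the density plateau and the charge gap are

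$$\mu_+=E_{N+1}-E_N,\qquad\mu_-=E_N-E_{N-1},\qquad\Delta=\mu_+-\mu_-.$$

At inverse temperature $\beta$ we use the periodic Green's function and the static susceptibility,

$$G_{ij}(\tau)=\langle T_\tau b_i(\tau)b_j^\dagger(0)\rangle,\qquad\chi_{ij}=\int_0^\beta G_{ij}(\tau)\,d\tau.$$

Both are nonnegative, since $b_i$, $b_i^\dagger$ and $e^{-\tau H}$ have nonnegative matrix elements.

### 2.2 Decoupled sites

For $t=0$ and $v_i=0$, a site holds $m$ bosons with probability $\pi_m\propto e^{-\beta[Um(m-1)/2-\mu m]}$. Let $\bar n$ be the mean occupation. The single-site Green's function and susceptibility are

$$g(\tau)=\sum_m(m+1)\pi_me^{-\tau(Um-\mu)},\qquad\chi_0=\sum_m(m+1)\frac{\pi_m-\pi_{m+1}}{Um-\mu},$$

where a vanishing denominator is treated by continuity. Since $g$ is convex on $(0,\beta)$, it never exceeds $g(0^+)=\bar n+1$.

The $n$th atomic plateau, $n\ge1$, is the interval where $e_+=Un-\mu$ and $e_-=\mu-U(n-1)$ are both positive. There, as $\beta\to\infty$,

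$$\chi_0\to\frac{n+1}{e_+}+\frac n{e_-}=\frac{\mu+U}{e_+e_-}. \tag{3}$$

The mean-field lobe is the part of this plateau where $J\chi_0<1$. Equivalently $f(\mu)>0$, with

$$f(\mu)=e_+e_--J(\mu+U)=\frac{\mathcal D}4-(\mu-\bar\mu)^2, \tag{4}$$

$$\mathcal D=U^2-2(2n+1)UJ+J^2,\qquad\bar\mu=\tfrac12[(2n-1)U-J].$$

For $J<J_*$ the edges of the lobe are $\mu_\pm^{\rm MF}=\bar\mu\pm\frac12\sqrt{\mathcal D}$, and their difference is (1).

## 3 Two copies of the system

### 3.1 A basis without signs

Take an independent copy of (2), with operators $b_i'$ and Hamiltonian $H'$. Introduce the canonical bosons

$$c_i=\frac{b_i+b_i'}{\sqrt2},\qquad d_i=\frac{b_i-b_i'}{\mathrm i\sqrt2},$$

and set $M_i=\hat n_i+\hat n_i'=c_i^\dagger c_i+d_i^\dagger d_i$. On each site, $bb'=(c^2+d^2)/2$ and $\hat n(\hat n-1)+\hat n'(\hat n'-1)=M(M-1)-2\hat n\hat n'$. Hence

$$\begin{aligned}H+H'={}&-\sum_{ij}t_{ij}(c_i^\dagger c_j+d_i^\dagger d_j)-\frac U4\sum_i(c_i^{\dagger2}+d_i^{\dagger2})(c_i^2+d_i^2)\\&+\sum_i\Big[\frac U2M_i(M_i-1)+(v_i-\mu)M_i\Big].\end{aligned} \tag{5}$$

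In the occupation basis of $c$ and $d$, no off-diagonal element of (5) is positive. Thus $e^{-\tau(H+H')}$ has nonnegative matrix elements, and every time-ordered thermal average of a product of $c,c^\dagger,d,d^\dagger$ is nonnegative.

### 3.2 The four-point function

Let $1,\dots,4$ denote space-time points, and expand $\langle T_\tau c_1c_2d_3^\dagger d_4^\dagger\rangle\ge0$ in the original operators. The two factors of $\mathrm i$ give a minus sign. Since the copies are independent and each conserves its particle number, we find

$$\langle T_\tau b_1b_2b_3^\dagger b_4^\dagger\rangle\le G_{13}G_{24}+G_{14}G_{23}. \tag{6}$$

At coinciding times, any fixed ordering of the operators is allowed.

This is the bosonic form of the inequality of Lebowitz (1974). We claim no novelty up to this point. The two-copy positivity and the resulting correlation inequalities go back to Miyao (2016), and Farhat *et al.* (2026b) used a refinement of them on a single site.

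### 3.3 Charged and neutral excitations

The form (5) also constrains the spectrum. We use an overlap argument in the spirit of Lieb and Mattis (1962), which Katsura and Tasaki (2013) applied to spin-1 bosons.

Set $\mu=0$ and fix the total particle number of the two copies to $2N$. Exchanging the copies sends $d\to-d$, so the even and odd states are those with an even and an odd number of $d$ bosons. Hopping moves either species anywhere, and the interaction converts pairs $cc\leftrightarrow dd$. The matrix (5) is therefore irreducible in each parity sector, and each sector has a unique, strictly positive ground state.

The operator $(\hat N-\hat N')^2$ commutes with $H+H'$ and with the exchange. It thus takes a definite value in each of these two ground states. That value is shared by any eigenvector with nonnegative components in the same sector, because the overlap cannot vanish. Two such vectors are

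$$\begin{aligned}(c_1^{\dagger2}+d_1^{\dagger2})^N|0\rangle&\propto(b_1^\dagger b_1'^\dagger)^N|0\rangle,\\c_1^\dagger d_1^\dagger(c_1^{\dagger2}+d_1^{\dagger2})^{N-1}|0\rangle&\propto(b_1^{\dagger2}-b_1'^{\dagger2})(b_1^\dagger b_1'^\dagger)^{N-1}|0\rangle.\end{aligned}$$

The first is even, with $(\hat N-\hat N')^2=0$. The second is odd, with $(\hat N-\hat N')^2=4$. The lowest even energy is consequently $2E_N$, and the lowest odd energy is $E_{N+1}+E_{N-1}$.

The symmetrized product of $\Psi_{N+1}$ and $\Psi_{N-1}$ is another even eigenstate. The antisymmetrized product of $\Psi_N$ and the first excited $N$-particle state, of energy $E_N^{(1)}$, is another odd eigenstate. Each lies strictly above the ground state of its sector, which proves:

**Result 1.** *For all potentials $v_i$ and all $N\ge1$,*

$$E_N^{(1)}-E_N>E_{N+1}+E_{N-1}-2E_N>0. \tag{7}$$

Thus $E_N$ is strictly convex, and no neutral excitation lies below the charge gap. For $\mu_-<\mu<\mu_+$, the state $\Psi_N$ is the unique ground state in the whole Fock space, and the spectral gap is exactly $\min(\mu_+-\mu,\mu-\mu_-)$.

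## 4 The random-phase approximation as an upper bound

### 4.1 Turning on the hopping

Write $t=t^0+\delta t$, where both symmetric matrices have nonnegative entries. The reference system $t^0$ need not be connected. We denote its Green's function and susceptibility by $G^0$ and $\chi^0$.

Let $G_s$ be the Green's function for the hopping $t^0+s\,\delta t$, with $0\le s\le1$. Its derivative is

$$\partial_sG_{s,ij}(\tau)=\sum_{kl}\delta t_{kl}\int_0^\beta d\tau'\Big[\langle T_\tau b_i(\tau)b_j^\dagger(0)(b_k^\dagger b_l)(\tau')\rangle-G_{s,ij}(\tau)\langle b_k^\dagger b_l\rangle\Big].$$

The subtracted term cancels one of the two pairings in (6). With $*$ denoting matrix multiplication together with convolution in time, we are left with

$$\partial_sG_s\le G_s*\delta t\,G_s. \tag{8}$$

Inequalities of this type were used for $\phi^4$ theory by Glimm and Jaffe (1974).

Suppose that $\delta t\,\chi^0$ has spectral radius below 1, and consider the series

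$$X_s=G^0+s\,G^0*\delta t\,G^0+s^2\,G^0*\delta t\,G^0*\delta t\,G^0+\cdots.$$

Its $k$th coefficient is bounded entrywise by $(\sup_\tau G^0)(\delta t\,\chi^0)^k$. The series and its derivative therefore converge uniformly, and $X_s$ satisfies (8) with equality. Subtracting,

$$\partial_s(G_s-X_s)\le(G_s-X_s)*\delta t\,G_s+X_s*\delta t\,(G_s-X_s).$$

Let $Y_s$ be the supremum, over sites and times, of the positive part of $G_s-X_s$. The kernels $G_s$ and $X_s$ are nonnegative, bounded, and equal at $s=0$. Hence $Y_s\le{\rm const}\int_0^sY_{s'}ds'$, and Gronwall's lemma gives $Y_s=0$.

**Result 2.** *If $\delta t\,\chi^0$ has spectral radius below 1, then $G_s\le X_s$ at all sites and times. In particular, entrywise,*

$$\chi_s\le\chi^0(1-s\,\delta t\,\chi^0)^{-1}. \tag{9}$$

### 4.2 Absence of condensation

For $t^0=0$, the series $X_1$ is the random-phase approximation of Sheshadri *et al.* (1993). Take $v_i=0$ and $J\chi_0<1$. Letting $\tau\to0^+$ gives

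$$\langle b_ib_j^\dagger\rangle\le(\bar n+1)\sum_{k\ge0}\chi_0^k(t^k)_{ij}.$$

The element $(t^k)_{ij}$ is at most $J^k$, and it vanishes for $k<r_{ij}$. Writing $\nu$ for the largest eigenvalue of the matrix $\langle b_i^\dagger b_j\rangle$, we obtain

$$\langle b_i^\dagger b_j\rangle\le(\bar n+1)\frac{(J\chi_0)^{r_{ij}}}{1-J\chi_0},\qquad\nu+1\le\frac{\bar n+1}{1-J\chi_0}. \tag{10}$$

At any temperature and chemical potential, condensation is thus impossible before the mean-field instability $J\chi_0=1$ is reached.

## 5 The Mott lobes at zero temperature

### 5.1 From a finite susceptibility to a gap

Assume that the reference system has a unique ground state, with $N_0\ge1$ particles. Let $K$ be its Hamiltonian minus its ground-state energy. In the spectral representation of $\chi^0$, the terms involving two excited states vanish exponentially as $\beta\to\infty$. What remains is

$$\chi^0_{ij}\to\langle b_iK^{-1}b_j^\dagger\rangle+\langle b_j^\dagger K^{-1}b_i\rangle. \tag{11}$$

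Suppose that $\delta t\,\chi^0$ has spectral radius below 1 in this limit. By (9), $\chi_s$ then stays bounded as $\beta\to\infty$, for every $s\le1$.

At $s=0$, the plateau edges for $N_0$ particles satisfy $\mu_-<\mu<\mu_+$. They vary continuously with $s$. If one of them reached $\mu$ at some $s>0$, Result 1 would give exactly two ground states, $\Psi_N$ and $\Psi_{N+1}$, with $N=N_0$ or $N_0-1$. Their contribution to the susceptibility would give

$$\liminf_{\beta\to\infty}\chi_{s,ii}/\beta\ge\tfrac12\langle\Psi_{N+1}|b_i^\dagger|\Psi_N\rangle^2.$$

The right side is nonzero because both states are strictly positive. This contradicts the boundedness of $\chi_s$, so neither edge reaches $\mu$.

**Result 3.** *Suppose that the reference system has a unique ground state, with $N_0\ge1$ particles, and that $\delta t\,\chi^0$ has spectral radius below 1 at zero temperature. Then $H$ also has a unique ground state, with $N_0$ particles.*

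### 5.2 Phase diagram and Mott gap

Apply this with $t^0=0$ to every $\mu$ in the mean-field lobe, and combine it with (7).

**Result 4.** *On any connected graph, with $v_i=0$, $N=nN_s$ and $J<J_*$,*

$$\mu_-\le\mu_-^{\rm MF},\qquad\mu_+\ge\mu_+^{\rm MF},\qquad E_N^{(1)}-E_N>\Delta\ge\Delta_{\rm MF}. \tag{12}$$

*Inside the mean-field lobe the density is exactly $n$, and the ground state obeys (10) with $\bar n=n$.*

For the cubic lattice at unit filling, the insulator is thereby established for $t/U<(3-2\sqrt2)/6\simeq0.0286$. This is 84% of the published Monte Carlo value $0.0341$ (Capogrosso-Sansone *et al.*, 2007). For comparison, Fernández *et al.* (2006) require $\mu<U/4$ and $t<\mu/2d-2^{11}d\,t^2/U$, using the constant they quote. In dimension $d=3$ this reaches $t/U\simeq0.0025$.

### 5.3 Disorder and clusters

Result 3 needs no translation invariance. If $|v_i|\le W$ and $[\mu-W,\mu+W]$ lies inside the mean-field lobe, every atomic susceptibility is below $1/J$. The insulator then survives for every such potential.

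One may also keep in $t^0$ all bonds inside a family of disjoint clusters. The hypothesis of Result 3 is then the linear stability condition of cluster mean-field theory (see e.g. Lühmann, 2013). The lobes obtained from that condition are therefore inner bounds too.

## 6 Beyond mean-field theory: the 1/z correction

We now assume that all sites are equivalent under the symmetries of the graph. Each has $z$ neighbours, with hopping $t=J/z$ and $v_i=0$. We set $U=1$ and take averages in $\Psi=\Psi_{nN_s}$. The letters $c$ and $C$ denote positive constants that depend only on $n$ and $J$.

### 6.1 Size of the quantum fluctuations

Define

$$\kappa=\sum_jt_{ij}\langle b_i^\dagger b_j\rangle,\qquad\sigma=\langle(\hat n_i-n)^2\rangle,\qquad p=\langle\Pi_i\rangle,$$

where $\Pi_i$ projects on $\hat n_i\ne n$. Let $\Omega=|n,\dots,n\rangle$ and $E_\Omega=\langle\Omega|H|\Omega\rangle$. The energy of $\Psi$ is $E_\Omega+N_s(\sigma/2-\kappa)$, and it cannot exceed $E_\Omega$. Therefore

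$$p\le\sigma\le2\kappa. \tag{13}$$

With $B_i=\sum_jt_{ij}b_j$, write $\kappa=\langle\Pi_ib_i^\dagger B_i\rangle+\langle B_i(1-\Pi_i)b_i^\dagger\rangle$. Since $\langle\hat n_i\rangle=n$,

$$\|b_i\Pi_i\Psi\|^2=np,\qquad\|(1-\Pi_i)b_i^\dagger\Psi\|^2\le np.$$

Also $\|B_i\Psi\|^2\le\|B_i^\dagger\Psi\|^2\le(\nu+1)zt^2$. The Cauchy–Schwarz inequality then gives

$$\kappa^2\le4np(\nu+1)J^2/z. \tag{14}$$

**A gap makes the fluctuations small.** We use a double commutator, as in Tasaki and Watanabe (2021). Let $a=N_s^{-1/2}\sum_ib_i$. The matrix $\langle b_i^\dagger b_j\rangle$ has nonnegative entries and equal row sums, so $\nu=\langle a^\dagger a\rangle\ge n$. At $\mu=0$,

$$2n-J=\langle[a,[H,a^\dagger]]\rangle\ge\mu_+(\nu+1)-\mu_-\nu=\mu_++\nu\Delta.$$

Convexity gives $\mu_-\ge E_1-E_0=-J$. It follows that

$$-J\le\mu_-<\mu_+\le2n,\qquad\nu+1\le2(n+1)/\Delta. \tag{15}$$

Together with (13) and (14), this yields

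$$\kappa\le\frac{16n(n+1)J^2}{z\Delta}. \tag{16}$$

**The fluctuations are at least of order $1/z$.** Let $J\le J_*/2$. Every term in the Dyson expansion of $\langle\Omega|e^{-(H-E_\Omega)}|\Omega\rangle$ is nonnegative. Keep only the histories in which each bond of a set of disjoint bonds carries one hop and its return. Each such bond has weight

$$\lambda=2n(n+1)t^2\int_0^1(1-\tau)e^{-\tau}d\tau=\frac{2n(n+1)t^2}{e}.$$

Hence $e^{N_s(\kappa-\sigma/2)}\ge\Xi(\lambda)\equiv\sum_{\mathcal M}\lambda^{|\mathcal M|}$, where $\mathcal M$ runs over the matchings of the graph.

In this dimer gas, each bond is occupied with probability at most $\lambda$. The derivative $\partial_\lambda\ln\Xi$ is the mean number of bonds with both ends uncovered, so it is at least $(zN_s/2)(1-2z\lambda)$. Integrating gives $\kappa\ge\frac12z\lambda(1-z\lambda)$.

Since $16n(n+1)J_*^2\le1$, we have $z\lambda\le1/(8e)$, and therefore $\kappa\ge n(n+1)J^2/(3z)$. We also have $\nu+1\le2(n+1)$, from (10) at the chemical potential where $\chi_0=1/J_*$. Inserting both in (14),

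$$p\ge\frac{n(n+1)J^2}{72z}\qquad(J\le J_*/2). \tag{17}$$

### 6.2 A particle–hole operator

For real $x$ and $y$, define on each site

$$Q^\dagger=b^\dagger\phi(\hat n),\qquad\phi(m)=\begin{cases}x,&m\ge n,\\-y,&m<n.\end{cases}$$

This operator weights the addition of a particle and the filling of a hole differently. Its commutator with $b^\dagger$ is

$$R\equiv[b^\dagger,Q^\dagger]=-(x+y)\sqrt{n(n+1)}\,|n+1\rangle\langle n-1|.$$

The commutator $F\equiv[b,Q^\dagger]$ is diagonal. It equals $x$ for $\hat n>n$, $-y$ for $\hat n<n$, and $F_n=(n+1)x+ny$ for $\hat n=n$. With $A^\dagger=N_s^{-1/2}\sum_iQ_i^\dagger$,

$$\sqrt{N_s}\,[H,A^\dagger]=\sum_iQ_i^\dagger(\hat n_i-\mu)-\sum_{ij}t_{ij}(R_ib_j+b_i^\dagger F_j). \tag{18}$$

Both bounds on the correction come from this identity.

### 6.3 Fluctuations enlarge the lobe

Let $J<1$. As reference system, take the same lattice with $J'=\frac12\min(J,J_*)$, and let $p'$ be its value of $p$. Consider any $\mu$ such that

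$$f(\mu)+(J-J')np'>0, \tag{19}$$

where $f$ is evaluated at the full hopping $J$.

The left side is a concave parabola, with its vertex inside the atomic plateau. It is negative at both ends of that plateau, because $\mu+1\ge n$ there. Hence $e_\pm>0$. Moreover (19) gives

$$e_+e_--J'(\mu+1)>(J-J')(\mu+1-np')\ge0,$$

so $J'\chi_0<1$. By Result 4, the reference system has a unique ground state, of density $n$.

Choose $x=1/e_+$ and $y=1/e_-$. Then $\phi(m)(m-\mu)\ge1$ for all $m$, the matrix element of $R$ is negative, and $F\le F_n=\chi_0$. For the reference system, (18) becomes the entrywise inequality

$$[K,A^\dagger]\ge(1-J'\chi_0)\,a^\dagger.$$

Apply to both sides the functional $L(O)=\langle aK^{-1}O\rangle+\langle OK^{-1}a\rangle$, taken in the reference ground state. It preserves entrywise inequalities, since that state is positive and $K^{-1}=\int_0^\infty e^{-\tau K}d\tau$ has nonnegative entries in the sectors with $nN_s\pm1$ particles.

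On the left, $L([K,A^\dagger])=\langle[a,A^\dagger]\rangle=\langle F_i\rangle$. On the right, (11) gives $L(a^\dagger)=\sum_j\chi^0_{ij}\equiv\hat\chi$. Whenever $\hat n\ne n$, $F$ lies below $\chi_0$ by at least $n(x+y)=n/(e_+e_-)$. Therefore

$$(1-J'\chi_0)\,\hat\chi\le\chi_0-\frac{np'}{e_+e_-}.$$

Combined with (3) and (19), this shows that $(J-J')\hat\chi<1$. That number is the spectral radius of $\delta t\,\chi^0$, since both matrices are nonnegative with constant row sums. Result 3 thus places $\mu$ inside the true plateau.

Finally we insert (17) into (19). Whenever the radicand is positive,

$$\pm(\mu_\pm-\bar\mu)\ge\frac12\sqrt{\mathcal D+\frac{n^2(n+1)\min(J,J_*)^3}{144\,z}}\qquad(J<1). \tag{20}$$

In particular, the gap remains open up to $J=J_*+c_n/z$, with $c_n>0$ depending only on $n$. Mean-field theory strictly underestimates the critical hopping at every finite connectivity.

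### 6.4 The enlargement is at most of order 1/z

Now let $J>0$ be arbitrary, let $\mu\in[\mu_-,\mu_+]$, and let $|x|,|y|\le C$. Since $\Psi$ is a ground state in the whole Fock space, $\langle[A,[H,A^\dagger]]\rangle\ge0$. By (18), this reads

$$\big\langle[Q_i,Q_i^\dagger(\hat n_i-\mu)]\big\rangle-\sum_jt_{ij}\big\langle F_iF_j+R_iR_j^\dagger+[Q,R]_i\,b_j+b_i^\dagger[Q,F]_j\big\rangle\ge0.$$

We compare each term with its value in $\Omega$, recalling from (15) that $\mu$ is bounded.

- The first operator is diagonal and grows at most linearly in $\hat n_i$. At $\hat n_i=n$ it equals $(n+1)x^2e_++ny^2e_-$. Its average differs from this by at most $C\sigma$.
- $F$ is bounded, so $|\langle F_iF_j\rangle-F_n^2|\le Cp$.
- $R^\dagger$ vanishes unless the site holds $n+1$ bosons, so $|\langle R_iR_j^\dagger\rangle|\le\|R_i^\dagger\Psi\|\,\|R_j^\dagger\Psi\|\le Cp$.
- $[Q,R]$ raises the occupation by one, and $[Q,F]$ lowers it by one. Each has at most two nonzero matrix elements, bounded in modulus by those of $Cb^\dagger$ and $Cb$ respectively. Since $\Psi$ is positive, these two terms contribute at most $C\kappa$ in modulus.

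Using (13) and (16), we arrive at

$$(n+1)x^2e_++ny^2e_--J[(n+1)x+ny]^2\ge-\frac C{z\Delta}. \tag{21}$$

For $J\le1/2$, choose $x=e_-$ and $y=e_+$. The left side becomes $(\mu+1)f(\mu)$, and $\mu+1\ge1/2$ by (15). Hence

$$(\mu_\pm-\bar\mu)^2\le\frac{\mathcal D}4+\frac C{z\Delta}. \tag{22}$$

If $J<J_*$, we may use $\Delta\ge\sqrt{\mathcal D}$ on the right, and the error is at most $C/z$. If $J=J_*$, then $\mathcal D=0$ and (22) gives $\Delta^3\le C/z$. If $J_*<J\le1/2$, then $\mathcal D<0$ and (22) forces $\Delta\le C/z$.

For $J>1/2$, take $(x,y)=(1,0)$ and $(0,1)$ in (21). Divide by $n+1$ and $n$ respectively, and add. Since $e_++e_-=1$, we get $(2n+1)J-1\le C/(z\Delta)$. The left side exceeds $1/2$, so again $\Delta\le C/z$.

Together with (20), this proves:

**Result 5.** *Fix $n\ge1$ and $J>0$, with $U=1$. On every connected vertex-transitive graph of connectivity $z$, whatever its size,*

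$$\begin{aligned}c/z&\le\Delta-\Delta_{\rm MF}\le C/z&&(J<J_*),\\c\,z^{-1/2}&\le\Delta\le C\,z^{-1/3}&&(J=J_*),\\0&<\Delta\le C/z&&(J>J_*).\end{aligned}$$

*For $J<J_*$, each edge of the lobe separately lies outside its mean-field position by an amount between $c/z$ and $C/z$.*

The sign and order of this shift agree with the formal strong-coupling series of Freericks and Monien (1996). The result here holds for every $J<J_*$ and does not rely on the convergence of an expansion in $t/U$.

## 7 Conclusion

The mean-field lobes of the Bose–Hubbard model are inner bounds on the true lobes, on every graph and at every integer filling. The mean-field gap bounds both the charged and the neutral excitations from below. On homogeneous lattices it is the limit of the charge gap as $z\to\infty$, so no better bound on that gap can be written in terms of $n$, $U$ and $zt$ alone. Inside the lobes, the correction is positive and of order $1/z$.

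Several questions remain. Beyond the tip we have shown that the gap is $O(1/z)$, but not that it vanishes in the thermodynamic limit or that a condensate forms. At the tip, the exponents of our two bounds do not match. The constant in (20) has not been optimized. Finally, the proofs need nonnegative hopping and on-site repulsion, so they do not cover magnetic flux or longer-range interactions.
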